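\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs,enumitem,float}
\usepackage{algorithm,algorithmic}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{leftmargin=*,itemsep=3pt,topsep=5pt}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\rr}{\mathbb R}
\newcommand{\mcS}{\mathcal S}
\newcommand{\mcA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\title{Zadeh's Rule is not Polynomial with Smallest-Index, Dantzig, or Random Tie-Breaking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the simplex method with Zadeh's least-entered rule. The rule does not specify how ties are broken, and the known superpolynomial lower bounds on linear programs break them by a procedure designed together with the instance. We prove lower bounds for three standard ways of breaking ties. When ties go to the smallest index or to the largest reduced cost, the method can require $2^{\Omega(n)}$ pivots on a linear program with $n$ equations and $O(n)$ variables. When ties are broken uniformly at random, it can require $2^{\Omega(n^{1/4})}$ pivots, with probability tending to one, on a linear program with $n$ equations and polynomially many variables. All counterexamples are discounted Markov decision processes of polynomial encoding length, so the bounds also hold for the corresponding policy-iteration methods.
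\end{abstract}

\section{Introduction}\label{sec:intro}

Zadeh's rule~\cite{zadeh} is a pivot rule for the simplex method that records how often each variable has entered the basis. At every iteration it selects an improving variable whose count is smallest. It was proposed as a remedy for examples of Klee--Minty type~\cite{kleeminty}, in which a few variables enter exponentially often while others are neglected. The rule is incomplete until one says how equal counts are treated, and this choice is not a minor one. The largest count can increase only at an iteration at which all improving variables are tied. Hence every exponentially long run contains exponentially many such iterations.

Good bounds for pivot rules are known under structural assumptions or with randomization. Dantzig's rule is strongly polynomial on Markov decision processes (MDPs) with a fixed discount factor (Ye~\cite{ye}) and on deterministic MDPs (Post and Ye~\cite{postye}). On general linear programs, the Random-Facet rule of Kalai~\cite{kalai} and of Matou\v{s}ek, Sharir, and Welzl~\cite{msw} takes a subexponential expected number of pivots.

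The first superpolynomial lower bound for Zadeh's rule was obtained by Friedmann~\cite{friedmann}, three decades after the rule was proposed. Disser and Hopp~\cite{disserhopp} corrected the tie-breaking in that proof, and Disser, Friedmann, and Hopp~\cite{dfh} established an exponential bound. In these results, ties are resolved by a procedure that is tailored to the construction and depends on the current basis; see the discussion in~\cite{dfh}. Thomas~\cite{thomas} proved an exponential bound with a fixed tie-breaking order, but on abstract cubes that are not known to arise from linear programs. The rule with random tie-breaking was analyzed in dimension three by Kaibel et al.~\cite{kmsz}.

Lower bounds for other rules do not fill this gap. Friedmann, Hansen, and Zwick~\cite{fhz,fhzpaths} treated Random-Edge and Random-Facet, and Avis and Friedmann~\cite{avisfriedmann} treated Cunningham's rule. Disser et al.~\cite{dlmm} covered whole classes of ranking-based rules, but allowed fewer than linearly many memory states, far too few to store Zadeh's counts. Recently, Zhong and Ye~\cite{zhongye} obtained an exponential bound for Howard's method on deterministic MDPs, and Mei~\cite{mei} and Qiao and Yao~\cite{qiaoyao} obtained exponential bounds for Dantzig's rule on deterministic games. It has therefore remained possible that Zadeh's rule becomes polynomial once it is completed by one of the usual tie-breaking rules.

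In this paper, we exclude this possibility for three such rules. Our starting point is the idea of Mei~\cite{mei}: pivots repeatedly build cycles that are then canceled, and the terms that order the values are chosen separately from the terms that select the pivot. We use the second set of terms to control entry counts. A cycle carries one bit of a binary counter. Its true reward is hidden until the cycle is complete, while much smaller terms cause its parts to be built and canceled in a regular pattern. As a result, every action that could advance the counter enters exactly once per increment, and Zadeh's counts cannot distinguish a high bit from a low one. Our contributions are as follows.
\begin{itemize}
\item With smallest-index tie-breaking, we construct an MDP with $4h+7$ states and $56h+68$ actions on which Zadeh's rule performs at least $(8h+5)2^h$ pivots. A rescaled MDP of the same size gives the same bound when ties go to the largest reduced cost.
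\item With uniformly random tie-breaking, we construct an MDP with $\Theta(h^4)$ states and polynomially many actions on which the rule performs at least $2^h$ pivots with probability $1-o(1)$.
\end{itemize}
We know of no earlier superpolynomial lower bound on linear programs for any of these three methods.

Several further ingredients come from earlier work. Raising counts by partly closing a cycle is due to Friedmann~\cite{friedmann} and is also central to~\cite{dfh}. Cycles with a small escape probability appear in~\cite{fearnley}. Parallel copies of actions, and races between cycles of increasing lengths, are used in~\cite{fhz}. Scaling reduced costs by a probability of returning to the same state is used in~\cite{fearnleysavani,dissermosis}. What we add is a pair of parallel actions at each cycle state, which keeps the counts of a closed cycle growing, and a timer that brings all these counts to the same value after every increment.

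Section~\ref{sec:prelim} fixes the notation and the method. Section~\ref{sec:det} gives the construction and the exponential bounds, Section~\ref{sec:random} treats random tie-breaking, and Section~\ref{sec:conclusion} lists the remaining questions.

\section{Preliminaries and the least-entered method}\label{sec:prelim}

We write $[n]=\{1,\ldots,n\}$ and abbreviate the signs $\pm1$ by $\pm$ in subscripts and superscripts.

\begin{definition}[MDP]
A discounted MDP consists of a finite state set $\mcS$, disjoint nonempty action sets $\mcA_s$ for $s\in\mcS$, a reward $c_a$ and a probability vector $p_a\in\rr^{\mcS}$ for each action $a$, and a discount factor $\gamma\in(0,1)$.
\end{definition}

Different actions may have the same data. A policy $\pi$ selects one action $\pi_s\in\mcA_s$ at each state. Its value vector $v^\pi$ and the reduced cost of $a\in\mcA_s$ are defined by
\[
v_s^\pi=c_{\pi_s}+\gamma p_{\pi_s}^Tv^\pi,\qquad r_a^\pi=c_a+\gamma p_a^Tv^\pi-v_s^\pi.
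\]
We maximize, so $a$ is \emph{improving} if $r_a^\pi>0$. The associated linear program is
\begin{equation}\label{eq:lp}
\max\ \sum_ac_ax_a\quad\text{s.t.}\quad\sum_{a\in\mcA_s}x_a-\gamma\sum_a(p_a)_s\,x_a=1\quad\forall s\in\mcS,\qquad x\geq0.
\end{equation}
The following facts are standard; see~\cite{puterman,ye}.

\begin{proposition}\label{prop:lp}
The feasible bases of \eqref{eq:lp} are exactly the policies, and every basic feasible solution is nondegenerate. At the basis $\pi$, the variable $x_a$ has reduced cost $r_a^\pi$. If $a\in\mcA_s$ enters, then $\pi_s$ leaves.
\end{proposition}

Thus the simplex method with Zadeh's rule takes the following form on \eqref{eq:lp}.

\begin{algorithm}[H]
\caption{The simplex method with Zadeh's rule}\label{alg:zadeh}
\begin{algorithmic}[1]
\REQUIRE An initial policy $\pi$ and a tie-breaking rule.
\STATE Set the count of every action to zero.
\STATE If no action is improving, return $\pi$. Otherwise, use the tie-breaking rule to choose an action $a$ among the improving actions of smallest count.
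\STATE Let $a$ enter $\pi$, increase its count by one, and go to Step~2.
\end{algorithmic}
\end{algorithm}

\emph{Smallest-index} tie-breaking chooses the first candidate in the fixed numbering of the actions, which is part of the input. \emph{Dantzig} tie-breaking chooses a candidate of largest reduced cost. \emph{Random} tie-breaking chooses a candidate uniformly, with fresh randomness at each iteration.

It is convenient to describe our examples with coefficients of both signs.

\begin{definition}[Signed system]
A signed system has $n$ states, action sets $\mcA_s$, and a parameter $\eps\in(0,1)$. Each action $a$ has an affine function $q_a$ of $y\in\rr^n$ of the form
\[
q_a(y)=f_a(y)\qquad\text{or}\qquad q_a(y)=(1-\eps)y(s')+\eps f_a(y).
\]
Here $s'$ is a state, and $f_a$ is an affine function whose linear coefficients have absolute values summing to at most $1/(4n)$.
\end{definition}

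\begin{lemma}\label{lem:signed}
In a signed system, the equations $y(s)=q_{\pi_s}(y)$ have a unique solution $y^\pi$ for every policy $\pi$. For any numbers $\theta_a\in(0,1]$, there is a discounted MDP with the same states and actions, and one additional absorbing state with one action, in which
\[
r_a^\pi=\theta_a\bigl(q_a(y^\pi)-y^\pi(s)\bigr)\qquad\forall\pi,\ \forall a\in\mcA_s.
\]
For rational data, its encoding length is polynomial in that of the system and the $\theta_a$.
\end{lemma}

\begin{proof}
For $v\in\rr^n$, let $\mu(v)=\sum_tv_t/(2n)$ and $y(s)=v_s-\mu(v)$. This change of variables has eigenvalues $1$ and $1/2$, so it is invertible. If $f_a(y)=c+\sum_t\lambda_ty(t)$ and $\lambda=\sum_t\lambda_t$, then
\[
f_a(y)+\mu(v)=c+\sum_t\Bigl(\lambda_t+\frac{1-\lambda}{2n}\Bigr)v_t.
\]
The coefficients on the right are nonnegative and sum to $(1+\lambda)/2\leq3/4$. For either form of $q_a$, the function $q_a(y)+\mu(v)$ therefore has nonnegative coefficients in $v$ with sum at most $1-\eps/4$. For $a\in\mcA_s$, set
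\[
Q_a(v)=(1-\theta_a)v_s+\theta_a\bigl(q_a(y)+\mu(v)\bigr),\qquad\gamma=1-\frac\eps4\min_{a'}\theta_{a'}.
\]
The coefficients of $Q_a$ are nonnegative and sum to at most $\gamma$. Take the constant term of $Q_a$ as the reward of $a$, and its coefficients divided by $\gamma$ as transition probabilities. Send the remaining probability to an absorbing state of reward zero. Since $Q_a(v)-v_s=\theta_a(q_a(y)-y(s))$, the value equations of this MDP are equivalent to those of the system, and the claims follow.
\end{proof}

We take $\theta_a=1$ unless stated otherwise, and we call $y^\pi(s)$ the value of $s$.

\section{An exponential lower bound with deterministic tie-breaking}\label{sec:det}

Cycles are indispensable for a lower bound against Zadeh's rule. Suppose that every transition from a nonabsorbing state leads to a state of smaller number or to an absorbing state. Once states $1,\ldots,j-1$ use optimal actions, a best action at state $j$ remains improving until that state is also optimal. In the meantime the largest count grows by at most one. With $n$ states and $m$ actions, there are thus at most $nm$ pivots, however ties are broken. Our construction escapes this argument because an improving action on a cycle can enter and be canceled exponentially often before the cycle is completed. We give it with general parameters so that it can be reused in Section~\ref{sec:random}.

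\subsection{The construction of the $h$-level counterexample}\label{subsec:construction}

Fix integers $h\geq2$, $T\geq1$, $K\geq12$, and $1\leq L_1\leq\cdots\leq L_h$. Let $\rho>0$ be small, as specified below, and let $\eps=\rho^{h+2}$.

Each level $i\in[h]$ has two \emph{cycles} $C_{i,+}$ and $C_{i,-}$. The cycle $C_{i,\sigma}$ has $2L_i$ states in the cyclic order
\[
u_1,\ w_1,\ u_2,\ w_2,\ \ldots,\ u_{L_i},\ w_{L_i}.
\]
We add the superscript $i,\sigma$ when needed, and write $s'$ for the state following $s$. There are also a state $z$ and \emph{timer} states $t_1,\ldots,t_{5T}$, and we put $t_0=z$. The number of states is $n=4\sum_iL_i+5T+1$. Define the affine functions
\begin{equation}\label{eq:forms}
\begin{aligned}
&D_h=-\rho^{-h},\qquad D_{i-1}=2\rho\bigl(y(u_1^{i,+})+y(u_1^{i,-})\bigr)-\rho^{1-i}\quad\forall i\in[h],\\
&\Phi=1-2y(t_{3T}),\qquad\Psi=1+2\sum_{p=1}^5(-1)^py(t_{pT}).
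\end{aligned}
\end{equation}
Table~\ref{tab:actions} lists all actions. The terms $D_i$ determine which cycles are worth completing. The terms $\Phi$ and $\Psi$ determine which of their individual actions are improving.

\begin{table}[H]
\centering
\begin{tabular}{llcl}
\toprule
State & Action & Copies & $q_a(y)$\\
\midrule
$u_j\in C_{i,\sigma}$ & exit & $K$ & $\rho(-L_h\Phi-j)$\\
$w_j\in C_{i,\sigma}$ & exit & $K$ & $\rho(L_h\Phi-j)$\\
$s\in C_{i,\sigma}$ & link $s^\beta$, for $\beta=\pm1$ & $1$ each & $(1-\eps)y(s')+\eps(\sigma D_i+\beta\rho\Psi)$\\
$z$ & $z^\beta$, for $\beta=\pm1$ & $1$ each & $\beta D_0$\\
$t_j$ & advance & $1$ & $(1-\eps)y(t_{j-1})$\\
$t_j$ & reset & $K$ & $j\rho$\\
\bottomrule
\end{tabular}
\caption{The actions of the $h$-level counterexample.}\label{tab:actions}
\end{table}

Exits and resets are called \emph{fast}, and links and advances are called \emph{slow}. A cycle state is \emph{linked} if it selects a link. A cycle is \emph{closed} if all its states are linked, and \emph{open} otherwise. The initial policy $\pi_0$ selects $z^-$ at $z$ and a fast action at every other state.

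We now choose $\rho$. For $\rho\leq1/(56n^2)$, Table~\ref{tab:actions} defines a signed system. All coefficients of $q_a$ are integer polynomials in $\rho$ of degree at most $h+3$, and the absolute values of the integers involved sum to $O(n)$. By Cramer's rule, every reduced cost of every policy is a quotient of integer polynomials in $\rho$ whose coefficients have absolute sum at most $2^P$, for some $P=O(n\log n)$. A nonzero polynomial of this kind has constant sign on $(0,2^{-P-1}]$. We take $P$ large enough that $2^{-P-1}\leq1/(56n^2)$ and set $\rho=2^{-P-1}$. The encoding length is then polynomial, and we may determine the improving actions by letting $\rho\to0$. In Subsection~\ref{subsec:properties}, $O(\cdot)$ refers to this limit with all other parameters fixed.

\subsection{Properties of values and reduced costs}\label{subsec:properties}

Fix a policy. Let $\chi_{i,\sigma}$ be $1$ if $C_{i,\sigma}$ is closed and $0$ otherwise, and define
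\begin{equation}\label{eq:d}
d_h=-1,\qquad d_{i-1}=2d_i(\chi_{i,+}-\chi_{i,-})-1\quad\forall i\in[h].
\end{equation}
These integers are odd and hence nonzero. We call $C_{i,\sigma}$ \emph{positive} if $\sigma d_i>0$ and \emph{negative} otherwise. For a cycle state $s$, let $e(s)$ be the value of $q_a(y^\pi)$ for an exit $a$ at $s$. If its cycle is open, let $\nu(s)$ be the first unlinked state strictly after $s$ in the cyclic order. Thus $\nu(s)=s$ precisely when $s$ is the only unlinked state.

\begin{lemma}\label{lem:values}
For every policy, the following statements hold.
\begin{enumerate}[label=(\roman*)]
\item $D_i=\rho^{-i}(d_i+O(\rho))$ for $0\leq i\leq h$.
\item The exits of a closed cycle are improving if and only if the cycle is negative.
\item If $s$ lies on an open cycle, then $q_a(y^\pi)=e(\nu(s))+O(\rho^2)$ for both links $a$ at $s$.
\item If $s$ is the only unlinked state of its cycle, then its links are improving if and only if the cycle is positive.
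\end{enumerate}
\end{lemma}

\begin{proof}
Unrolling the value equations along a cycle expresses each of its values as a convex combination of the numbers $f_a(y)$ of the actions selected on that cycle. Put $\hat y=\rho^iy$ at level $i$, and $\hat y=y$ at $z$ and at the timer states. For $i<h$ we have
\[
\rho^iD_i=2\bigl(\hat y(u_1^{i+1,+})+\hat y(u_1^{i+1,-})\bigr)-1,
\]
and every occurrence of $\Phi$ or $\Psi$ carries a factor $\rho$. List the states in the order level $h,\ldots,$ level $1$, $z,t_1,\ldots,t_{5T}$. The value equations become $\hat y=b+N\hat y+\rho N'\hat y$, where $b,N,N'$ are bounded and $N$ is strictly lower triangular. Hence $\hat y=O(1)$. In particular, $\Phi,\Psi=O(1)$, $e(s)=O(\rho)$, and $\eps D_i=O(\rho^2)$.

On an open cycle, unrolling up to $\nu(s)$ now gives (iii), and shows that all values are $O(\rho)$. On a closed cycle $C_{i,\sigma}$, all values equal $\sigma D_i+O(\rho)$. Substituting these estimates into \eqref{eq:forms} gives (i) by downward induction, and (ii) follows. In the situation of (iv), the reduced cost of either link is
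\[
\sum_{l=0}^{2L_i-1}\eps(1-\eps)^l\bigl(\sigma D_i+O(\rho)-e(s)\bigr),
\]
which has the sign of $\sigma d_i$.
\end{proof}

Let $b_i=1$ if level $i$ has a closed cycle, and $b_i=0$ otherwise, with $b_{h+1}=0$. The \emph{counter} of the policy is $\sum_ib_i2^{i-1}$. A policy is \emph{stable} if all its improving actions are slow.

\begin{lemma}\label{lem:stable}
\begin{enumerate}[label=(\roman*)]
\item If no exit is improving, then every closed cycle is positive and $d_i=2b_{i+1}-1$ for $0\leq i\leq h$.
\item In a stable policy, the timer states selecting their advance are $t_1,\ldots,t_\ell$ for some $0\leq\ell\leq5T$. The only improving timer action is the advance at $t_{\ell+1}$, if $\ell<5T$. With $p=\lfloor\ell/T\rfloor$, we have $\Psi=(-1)^p+O(\rho)$. Moreover, $\Phi=1+O(\rho)$ if $p\leq2$, and $\Phi=-1+O(\rho)$ if $p\geq3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Closed cycles are positive by Lemma~\ref{lem:values}(ii). If $|d_i|=1$, this gives $d_i(\chi_{i,+}-\chi_{i,-})=b_i$, so (i) follows from \eqref{eq:d} by downward induction.

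In a stable policy, $y(z)=|D_0|=1+O(\rho)$. If $j\geq2$ and $t_{j-1}$ selects a reset, then the advance at $t_j$ is worth $(1-\eps)(j-1)\rho<j\rho$. It is then not improving, and stability prevents it from being selected. The advanced states therefore form an initial segment. Their values are $1+O(\rho)$, and the other timer values are $O(\rho)$. Statement (ii) follows from \eqref{eq:forms}.
\end{proof}

We call $p\in\{0,\ldots,5\}$ the \emph{phase} of a stable policy. In phases $0,1,2$, the states $w_j$ are \emph{high} and the states $u_j$ are \emph{low}. In phases $3,4,5$, these roles are exchanged. Write $o_j$ for the high state with index $j$ on a given cycle. By Lemma~\ref{lem:stable}(ii),
\begin{equation}\label{eq:exit}
e(o_j)=\rho(L_h-j)+O(\rho^2),\qquad e(s)=-\rho(L_h+j)+O(\rho^2)\quad\text{if $s$ is low with index $j$}.
\end{equation}
Thus the exit values on a cycle differ at order $\rho$, those of the high states decrease with the index, and those of the low states are smaller still. By Lemma~\ref{lem:values}(iii), whenever $\nu(s)\neq s$ we obtain the following criterion.
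\begin{equation}\label{eq:criterion}
\begin{aligned}
&\text{If $s$ is unlinked, its links are improving if and only if $e(\nu(s))>e(s)$.}\\
&\text{If $s$ is linked, its exits are improving if and only if $e(\nu(s))<e(s)$.}
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:cycle}
Consider a stable policy in phase $p$ and an open cycle $C$ at level $i$.
\begin{enumerate}[label=(\roman*)]
\item There is $k=k(C)\in[L_i]$ such that $o_j$ is unlinked if and only if $j\leq k$. For $j>k$, all states from $o_j$ forward to $o_1$, excluding $o_1$, are linked.
\item No link at $o_j$ with $j<k$ is improving. If $C$ is positive and all its low states are linked, then both links at $o_k$ are improving.
\item Both links at every unlinked low state of $C$ are improving.
\item At a linked state $s$ of any cycle, open or closed, the unselected link $s^\beta$ is improving if and only if $\beta=(-1)^p$.
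\end{enumerate}
\end{lemma}

\begin{proof}
By stability and \eqref{eq:criterion}, every linked state $s$ of $C$ has $e(\nu(s))>e(s)$. Hence $o_1$, whose exit value is largest, is unlinked. If $o_j$ is linked, then $\nu(o_j)$ is a high state of smaller index. The first such state after $o_j$ is $o_1$, so $\nu(o_j)=o_1$. This proves (i).

For $j<k$, the state $\nu(o_j)$ is either low or equal to $o_{j+1}$, so the links at $o_j$ are not improving. If all low states are linked, then $\nu(o_k)=o_1$. We apply \eqref{eq:criterion} when $k>1$ and Lemma~\ref{lem:values}(iv) when $k=1$, which proves (ii). For a low state $s$, statement (i) shows that $\nu(s)$ is high, which proves (iii). Finally, the reduced cost in (iv) is exactly $2\beta\eps\rho\Psi$.
\end{proof}

By Lemma~\ref{lem:values}(iv) and Lemma~\ref{lem:cycle}(i), a pivot from a stable policy can close a cycle only if that cycle is positive and the entering action is a link at $o_1$. If the counter is less than $2^h-1$, the \emph{target} is the positive cycle at the lowest level $i$ with $b_i=0$.

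We next describe what follows a slow pivot under the priority condition
\begin{enumerate}[label=(R\arabic*)]
\item If a fast action is improving, then a fast action enters. Otherwise, if an action at $z$ is improving, then it enters.
\end{enumerate}

\begin{lemma}\label{lem:step}
Suppose that an improving slow action $a$ enters a stable policy, and that (R1) holds until the next stable policy is reached.
\begin{enumerate}[label=(\roman*)]
\item Suppose that $a$ closes no cycle. If $a$ is not the advance at $t_{3T}$, the new policy is already stable. If it is, only exits enter before the next stable policy. In both cases the set of closed cycles is unchanged.
\item Suppose that $a$ closes the target. Then a sequence of fast actions enters, followed by one action at $z$. The resulting policy is stable, its counter is larger by one, and every timer state selects a reset. Each of its positive open cycles was also open before $a$ entered.
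\end{enumerate}
\end{lemma}

\begin{proof}
A fast action can be improving only at a state that selects a slow action, so every sequence of fast pivots is finite.

(i) The numbers $d_i$ are unchanged. By Lemma~\ref{lem:values}, no exit of a closed cycle and no action at $z$ becomes improving. The advanced timer states still form an initial segment, so no reset becomes improving. These facts persist while exits of open cycles enter. If $a$ is not the advance at $t_{3T}$, the leading terms in \eqref{eq:exit} are also unchanged. The function $\nu$ changes only if $a$ is a link at an unlinked state $s$. In that case $e(\nu(s))>e(s)$, and the states that had $s$ as their next unlinked state now have $\nu(s)$. By \eqref{eq:criterion}, no exit is improving.

(ii) Let $i$ be the level of the target. The number $d_j$ depends only on the levels above $j$. By downward induction, the closed cycles at levels $j\geq i$ remain positive and closed while fast actions enter. Consider the first policy at which no fast action is improving. Lemma~\ref{lem:stable}(i) applies to it.

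Since $b_i$ has changed, $d_{i-1}$ has changed sign. If $i\geq2$, the previously closed cycle at level $i-1$ is now negative and hence open. The other cycle at that level is still open, so $b_{i-1}$ has changed from $1$ to $0$. Continuing downward, we find that $b_{i-1},\ldots,b_1$ are now zero and that $d_{i-1},\ldots,d_0$ have all changed sign. The counter has thus increased by one, and every cycle that was opened is negative.

The state $z$ still selects its old action, so $y(z)=-1+O(\rho)$. Since no reset is improving, $t_1$ selects a reset, and by induction so does every $t_j$. Now the other action at $z$ enters. No selected action depends on $y(z)$, so no other value changes, and the policy is stable.
\end{proof}

\subsection{The exponential lower bound}\label{subsec:lower}

We divide the run into epochs $M=0,1,\ldots$. Epoch $0$ starts at $\pi_0$, which is stable, is in phase $0$, and has counter $0$. During epoch $M$, a slow action is \emph{fresh} if its count is $M$. The epoch ends at the first stable policy at which no fresh action is improving. For $M\geq1$, we say that the run is \emph{ready for epoch $M$} if, at the end of epoch $M-1$,
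\begin{itemize}
\item the policy is in phase $5$ and has counter $M-1$;
\item every slow action has count exactly $M$;
\item exactly $M-1$ pivots have occurred at $z$.
\end{itemize}
The run is ready for epoch $0$ by convention. We call epoch $M$ \emph{regular} if (R1) holds throughout it and the following conditions are satisfied.
\begin{enumerate}[label=(R\arabic*),start=2]
\item If $M\geq1$, the first cycle to be closed in the epoch is the target.
\item No pivot from a stable policy in phase $0$, $1$, or $2$ closes a cycle.
\item For $0\leq p\leq4$, let $\beta=(-1)^p$. When the advance at $t_{(p+1)T}$ is chosen, no fresh link $s^\beta$ at a state $s$ that is low in phase $p$ is improving.
\end{enumerate}
The next lemma shows that a regular epoch increments the counter and leaves all slow actions tied.

\begin{lemma}\label{lem:epoch}
Let $0\leq M<2^h$. If the run is ready for epoch $M$ and this epoch is regular, then the run is ready for epoch $M+1$. Moreover, every link at a state $u_j$ enters before the end of phase $2$.
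\end{lemma}

\begin{proof}
At a stable policy only slow actions are improving, and their counts are at least $M$. Hence every slow action that enters during the epoch is fresh.

Suppose that $M\geq1$. Until a cycle is closed, all policies are stable and in phase $5$, and no state becomes unlinked, by Lemma~\ref{lem:step}(i). The links at the unlinked states of the target are therefore fresh, and one of them is improving by Lemma~\ref{lem:cycle}(ii) and (iii). So the epoch does not end before a cycle is closed. By (R2) and Lemma~\ref{lem:step}(ii), the run makes one pivot at $z$ and reaches a stable policy with counter $M$ and no advanced timer state. All advances are still fresh. For $M=0$, the initial policy has these properties.

From this point on, the next advance is fresh and improving until phase $5$ is reached, provided that no further cycle is closed. By (R3), no cycle is closed in phases $0,1,2$. Say that phase $p\leq4$ ends when the advance at $t_{(p+1)T}$ is chosen, and that phase $5$ ends with the epoch. Let $s$ be low in phase $p$ and let $\beta=(-1)^p$. By Lemma~\ref{lem:cycle}(iii) and (iv), the link $s^\beta$ is either selected or improving at every stable policy of that phase. By (R4), or by the definition of an epoch when $p=5$, we conclude that
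\begin{equation}\label{eq:flush}
\text{if $s^\beta$ is fresh at the end of phase $p$, then it is selected at that time.}
\end{equation}

We claim that neither link at $s$ is fresh at the end of the three phases in which $s$ is low. Suppose that $s^\beta$ is. Among these phases there are two consecutive ones, $p-1$ and $p$, with $(-1)^p=\beta$. By \eqref{eq:flush}, $s^\beta$ is selected at the end of phase $p$. It has not entered during the epoch, so it has been selected since the epoch began. Hence $s^{-\beta}$ is fresh and unselected at the end of phase $p-1$. This contradicts \eqref{eq:flush} for that phase.

In particular, no link at a state $u_j$ is fresh after phase $2$. In phases $3,4,5$, closing a cycle requires a link at $u_1$, so no cycle is closed. The claim therefore applies to the states $w_j$ as well. Every slow action has entered exactly once during the epoch, and the lemma follows.
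\end{proof}

The parallel copies make (R1) almost automatic.

\begin{lemma}\label{lem:priority}
Suppose that the run is ready for epoch $M$ and that (R1)--(R4) have not yet been violated in this epoch. Then the next pivot can violate (R1) only if $M\leq2$ and a tie at count zero is broken against an improving fast action. In that case, at least $K-6$ improving fast actions have count zero.
\end{lemma}

\begin{proof}
If a fast action at $s$ is improving, then all $K$ copies are. Each fast pivot at $s$ is preceded by its own slow pivot at $s$, and $s$ has at most two slow actions. Hence the counts of the copies sum to at most $2(M+1)$. Since $K\geq12$, some copy has count at most $\lfloor(M+1)/6\rfloor$.

An action at $z$ is improving only when $M\geq1$, between the closing of the target and the pivot at $z$. The two actions at $z$ enter alternately, so its count is $\lfloor(M-1)/2\rfloor<M$. Slow actions have count at least $M$. Thus an improving action at $z$ always takes precedence over them. For $M\geq3$ we have $\lfloor(M+1)/6\rfloor<\lfloor(M-1)/2\rfloor$, so (R1) holds. For $M\leq2$, the counts of the copies sum to at most $6$, and the statement follows.
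\end{proof}

For the deterministic bounds, we choose
\begin{equation}\label{eq:det}
T=1,\qquad L_1=\cdots=L_h=1,\qquad K=12,
\end{equation}
so that each cycle has two states $u$ and $w$. We number the actions in the following order:
\begin{equation}\label{eq:order}
\begin{gathered}
\text{fast actions};\quad z^+,z^-;\quad\text{links at the states $u$, by increasing level};\\
\text{advances at }t_1,t_2,t_3;\quad\text{links at the states $w$};\quad\text{advances at }t_4,t_5.
\end{gathered}
\end{equation}
Orders that are not specified are arbitrary.

\begin{theorem}\label{thm:det}
For every integer $h\geq2$, consider the construction with the parameters \eqref{eq:det} and the initial policy $\pi_0$. The following statements hold.
\begin{enumerate}[label=(\roman*)]
\item The resulting MDP has $4h+7$ states, $56h+68$ actions, and encoding length polynomial in $h$.
\item With the numbering \eqref{eq:order} and smallest-index tie-breaking, Algorithm~\ref{alg:zadeh} performs at least $(8h+5)2^h$ pivots.
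\item There are factors $\theta_a$ in Lemma~\ref{lem:signed}, of polynomial encoding length, for which Algorithm~\ref{alg:zadeh} with Dantzig tie-breaking performs the same pivots.
\end{enumerate}
\end{theorem}

\begin{proof}
The system has $4h+6$ states and $14\cdot4h+2+13\cdot5=56h+67$ actions. Lemma~\ref{lem:signed} adds one of each, which proves (i).

For (ii), we show by induction that epochs $0,\ldots,2^h-1$ are regular and that every state $w$ is linked at the end of each of them. Condition (R1) follows from Lemma~\ref{lem:priority}, since the fast actions come first in \eqref{eq:order}.

Let $M\geq1$, and let the target be at level $i$. Its state $w$ is linked by the induction hypothesis. By Lemma~\ref{lem:cycle}(ii), the links at its state $u$ are fresh and improving until a cycle is closed. By \eqref{eq:order}, all pivots up to that time are at states $u$ of levels at most $i$. The target is the only positive open cycle on these levels, so (R2) holds.

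In phases $0,1,2$, the next advance is fresh and improving and precedes all links at states $w$. None of these links enters, and closing a cycle in these phases requires one of them. This gives (R3). In every phase $p\leq4$, the links at the low states precede the advance that ends the phase. This gives (R4).

By Lemma~\ref{lem:epoch}, each link at a state $w$ enters during the epoch. We have seen that this happens only in phases $3,4,5$. By Lemma~\ref{lem:step}(i), no exit enters after the first stable policy of phase $3$. All states $w$ are therefore linked at the end of the epoch, which completes the induction. Each of the $8h+5$ slow actions enters once in each of the $2^h$ epochs, and (ii) follows.

For (iii), Cramer's rule gives an integer $P'$, polynomial in $h$, such that all positive reduced costs of all policies lie in $[2^{-P'},2^{P'}]$. Give the action numbered $j$ the factor $\theta_a=2^{-(2P'+1)j}$. The improving actions are unchanged, and among them a smaller number now means a strictly larger reduced cost.
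\end{proof}

By Proposition~\ref{prop:lp}, we obtain the following bound for linear programming.

\begin{corollary}
With smallest-index or Dantzig tie-breaking, Zadeh's rule requires $2^{\Omega(n)}$ pivots in the worst case on linear programs with $n$ equations, $O(n)$ variables, and encoding length polynomial in $n$.
\end{corollary}

\subsection{A two-level example}

Take $h=2$ in \eqref{eq:det}. The signed system has $14$ states and $21$ slow actions. Table~\ref{tab:example} shows its four epochs.

\begin{table}[H]
\centering\small
\begin{tabular}{cccccc}
\toprule
Epoch & Cycle closed & Cycle opened & Pivot at $z$ & Final $b_2b_1$ & Final slow counts\\
\midrule
0 & none & none & none & 00 & 1\\
1 & $C_{1,-}$ & none & $z^+$ & 01 & 2\\
2 & $C_{2,-}$ & $C_{1,-}$ & $z^-$ & 10 & 3\\
3 & $C_{1,+}$ & none & $z^+$ & 11 & 4\\
\bottomrule
\end{tabular}
\caption{The epochs of the two-level example.}\label{tab:example}
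\end{table}

At the start of epoch $1$, either of $C_{1,-}$ and $C_{2,-}$ could be closed by one pivot. Their links have equal counts, so the numbering selects $C_{1,-}$. The timer is then reset, and an exit cancels the link at the state $w$ of $C_{2,-}$. The two links at its state $u$ enter in phases $0,1,2$. An exit then unlinks $u$, and the two links at $w$ enter in phases $3,4,5$. Meanwhile, each state of the closed cycle $C_{1,-}$ switches between its two links. All slow counts are thus equal again, although only one cycle has been completed.

\section{A superpolynomial lower bound with random tie-breaking}\label{sec:random}

With random tie-breaking, we can no longer place the advances between the links at $u$ and the links at $w$. We instead use Lemma~\ref{lem:cycle}: the low states of a cycle can be linked in parallel, but its high states can only be linked one after another. A phase of moderate length is then long enough for the low states and too short for the high states. Making the cycles longer at higher levels lets the target close first.

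\subsection{The counterexample with long cycles}

In the construction of Subsection~\ref{subsec:construction}, choose
\begin{equation}\label{eq:rand}
T=16h,\qquad\Lambda=64h^2,\qquad L_i=i\Lambda\quad\forall i\in[h],\qquad K=n^3,
\end{equation}
where $n=128h^3(h+1)+80h+1$ is the number of states of the signed system. We first follow the number $k(C)$ of unlinked high states through an epoch. Closing $C$ is counted as a decrease of $k(C)$ from $1$ to $0$.

\begin{lemma}\label{lem:gap}
Suppose that the run is ready for an epoch and that (R1)--(R4) hold up to the time under consideration. Let $C$ be a positive open cycle at level $i$.
\begin{enumerate}[label=(\roman*)]
\item At the first stable policy of phase $0$, we have $k(C)=L_i$.
\item The number $k(C)$ does not decrease in the passage from phase $2$ to phase $3$.
\item Apart from this passage and the closing of the target, $k(C)$ changes only when a link at $o_{k(C)}$ enters, and it then decreases by one.
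\end{enumerate}
\end{lemma}

\begin{proof}
Statement (i) is clear for $\pi_0$. In a later epoch, $C$ was open just before the target was closed, by Lemma~\ref{lem:step}(ii). That policy was in phase $5$, so $u_1$ was unlinked, and it has remained so. If $k(C)<L_i$ in phase $0$, Lemma~\ref{lem:cycle}(i) would force both $w_{L_i}$ and $u_1$ to be linked. This proves (i).

If $w_1,\ldots,w_k$ are unlinked at the end of phase $2$, they are unlinked at the first stable policy of phase $3$. There, Lemma~\ref{lem:cycle}(i) allows $u_j$ to be linked only if $w_j$ is linked. This proves (ii). Statement (iii) follows from Lemmas~\ref{lem:cycle}(ii) and~\ref{lem:step}(i).
\end{proof}

\subsection{The superpolynomial lower bound}

Let the \emph{ideal run} be the following process. It obeys (R1), choosing uniformly among the improving fast actions of smallest count when there are any, and it agrees with Algorithm~\ref{alg:zadeh} with random tie-breaking at stable policies. We stop it at the first violation of (R2)--(R4).

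We embed the ideal run in continuous time. At a stable policy, each fresh improving action enters at rate $1$, independently of the others. All other pivots take no time. The next action is then uniform among the fresh improving actions, as required.

Let $\Gamma_N$ denote a sum of $N$ independent exponential variables of mean $1$. The Chernoff bound gives
\begin{equation}\label{eq:tail}
\Pr(\Gamma_N\geq N+x)\leq e^{-x^2/(4N)},\qquad\Pr(\Gamma_N\leq N-x)\leq e^{-x^2/(4N)}\qquad\forall\,0\leq x\leq N.
\end{equation}
If a counting process has rate at most $2$ at all times, the time of its $N$th jump stochastically dominates $\Gamma_N/2$.

Call an epoch \emph{successful} if it is regular and, at its end,
\begin{equation}\label{eq:invariant}
k(C)\geq L_j-24T\qquad\text{for every level $j$ and every positive open cycle $C$ at level $j$}.
\end{equation}

\begin{lemma}\label{lem:success}
Let $h\geq14$ and $0\leq M<2^h$. Conditional on any history of the ideal run in which epochs $0,\ldots,M-1$ are successful, epoch $M$ is successful with probability $1-O(ne^{-h})$, with an absolute implied constant.
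\end{lemma}

\begin{proof}
By Lemma~\ref{lem:epoch}, the run is ready for epoch $M$. We list $O(n)$ exceptional events, each of probability at most $e^{-h}$, and show that the epoch is successful if none of them occurs. Each time bound below is understood to hold unless the stage in question has already been ended by the closing of a cycle or by the stopping of the run.

We first verify (R2) for $M\geq1$. Let the target be at level $i$. Until the first cycle is closed, the phase is $5$ and no state becomes unlinked. Each unlinked low state of the target has two fresh improving links, by Lemma~\ref{lem:cycle}(iii). It is linked by time $T$, except with probability $e^{-2T}$. Once all these states are linked, Lemma~\ref{lem:cycle}(ii) shows that $k$ decreases at rate exactly $2$ on the target. At most $L_i$ decreases are needed. We apply \eqref{eq:tail} with $x=\Lambda/4$ and $N=L_i\leq h\Lambda$. Except with probability $e^{-\Lambda/(64h)}=e^{-h}$, a cycle is closed by time
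\[
\tau=T+\tfrac12\bigl(L_i+\Lambda/4\bigr).
\]
Any other positive open cycle lies at a level $j>i$. By \eqref{eq:invariant} and Lemma~\ref{lem:gap}(iii), it needs at least $L_j-24T\geq L_i+\Lambda-24T$ decreases, which occur at rate at most $2$. By \eqref{eq:tail}, except with probability $e^{-h}$, it is not closed before time
\[
\tfrac12\bigl(L_i+3\Lambda/4-24T\bigr)=\tau+\Lambda/4-13T>\tau.
\]
The last inequality holds because $\Lambda/4=16h^2>208h=13T$. Negative cycles cannot be closed, so (R2) holds.

In each of phases $0,\ldots,4$, exactly one advance is improving at any stable policy, and it is fresh. The duration of the phase is therefore distributed as $\Gamma_T$. By \eqref{eq:tail}, it is less than $T/2$ with probability at most $e^{-T/16}=e^{-h}$, and more than $2T$ with probability at most $e^{-T/4}$. We exclude these events.

Next consider (R3). Let $C$ be a positive open cycle at level $j$ at the start of phase $0$. By Lemma~\ref{lem:gap}, $k(C)$ starts at $L_j$ and decreases at rate at most $2$ during phases $0,1,2$. These phases last at most $6T$ in total. The probability of $24T$ decreases within this time is at most
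\[
\Pr(\Gamma_{24T}\leq12T)\leq e^{-3T/2}.
\]
Outside this event, $k(C)>L_j-24T>0$ throughout these phases, so (R3) holds.

For (R4), fix $p\leq4$, let $\beta=(-1)^p$, and let $s$ be low in phase $p$. Suppose that $s^\beta$ is fresh at the first stable policy of the phase. If it is selected, it stays selected throughout the phase, by Lemmas~\ref{lem:cycle}(iv) and~\ref{lem:step}(i). Otherwise it is improving until it enters, by Lemma~\ref{lem:cycle}(iii) and (iv). It then enters within time $T/2$, except with probability $e^{-T/2}$. Since the phase lasts at least $T/2$, condition (R4) holds.

The epoch is thus regular. By Lemma~\ref{lem:epoch}, no link at a state $u_j$ enters in its phases $3,4,5$. By Lemma~\ref{lem:gap}(ii) and (iii), the bound $k(C)>L_j-24T$ persists to the end of the epoch. This proves \eqref{eq:invariant}.
\end{proof}

It remains to compare the ideal run with the actual one.

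\begin{theorem}\label{thm:random}
For every integer $h\geq14$, consider the construction with the parameters \eqref{eq:rand} and the initial policy $\pi_0$. The following statements hold.
\begin{enumerate}[label=(\roman*)]
\item The resulting MDP has $n+1=\Theta(h^4)$ states, $O(n^4)$ actions, and encoding length polynomial in $h$.
\item Algorithm~\ref{alg:zadeh} with random tie-breaking performs at least $2^h$ pivots with probability $1-O(h^{-4})$.
\end{enumerate}
\end{theorem}

\begin{proof}
Each state has at most $K+2$ actions, so (i) follows from \eqref{eq:rand} and Lemma~\ref{lem:signed}.

By Lemma~\ref{lem:success}, epochs $0,\ldots,2^h-1$ of the ideal run are all successful with probability $1-O(n(2/e)^h)$. In that event every slow action enters $2^h$ times.

Couple the actual run with the ideal run until the actual run first violates (R1). This is possible because, whenever a fast action is improving, the actual choice conditioned on being fast is the ideal choice. By Lemma~\ref{lem:priority}, a first violation can occur only in epochs $0,1,2$, at an iteration at which at least $K-6$ improving fast actions have count zero. There are at most $2n$ actions that are not fast, so the probability of a violation at such an iteration is at most $2n/(K-6)$. The ideal run has at most $6n$ such iterations, since it makes at most six fast pivots at each state in these epochs. The coupling therefore fails with probability at most $12n^2/(n^3-6)=O(1/n)$, and (ii) follows.
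\end{proof}

\begin{corollary}
With random tie-breaking, Zadeh's rule requires $2^{\Omega(n^{1/4})}$ pivots in the worst case, both in expectation and with probability $1-o(1)$, on linear programs with $n$ equations and encoding length polynomial in $n$.
\end{corollary}

\section{Conclusions}\label{sec:conclusion}

We showed that Zadeh's rule is not polynomial when it is completed by smallest-index, Dantzig, or random tie-breaking. The bounds are $2^{\Omega(n)}$ in the first two cases and $2^{\Omega(n^{1/4})}$ in the third, and they hold already for discounted MDPs. In all three cases, building and canceling parts of cycles keeps the relevant counts equal, so that the history carries no information about the importance of a pivot.

Our instances depend on the tie-breaking rule, and they contain parallel actions. We do not prove that a single family of linear programs is hard for every way of breaking ties, and that question is still open. It would also be of interest to treat steepest-edge and largest-increase tie-breaking, and to decide whether the bound for random tie-breaking can be raised to $2^{\Omega(n)}$.

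\end{document}
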